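\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathsf E}
\newcommand{\PP}{\mathsf P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bS}{\mathbf S}
\newcommand{\I}{\mathcal I}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gq}{\mathfrak q}
\newcommand{\gr}{\mathfrak r}
\newcommand{\gc}{\mathfrak c}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{asm}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\title[Spherical averages for groups with few detours]{Convergence of spherical averages\\ for groups with few detours,\\ including free Burnside groups}
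\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a maximal inequality, and pointwise convergence along residue classes of radii, for the spherical averages of any finitely generated group in which all but an exponentially small proportion of the elements admit no short detour around the midpoint of a geodesic. The proof uses no Markov coding, no action on a hyperbolic space and no element of infinite order. As an application, the spherical averages of a free Burnside group of large odd exponent converge almost surely to the conditional expectation, for every measure-preserving action and every function in $L^p$, $p>1$. The same holds for certain Tarski monsters with an arbitrary finite generating set.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Formulation of the main results}
Fix an infinite group $G$ together with a finite symmetric generating set $G_0$. Write $|g|$ for the word length and $S(n)=\{g\in G:|g|=n\}$. Given a measure-preserving action of $G$ on a Lebesgue probability space $(X,\mu)$, the spherical averages of a function $f$ on $X$ are
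\begin{equation*}
\bS_n(f)(x)=\frac1{\#S(n)}\sum_{g\in S(n)}f(gx).
\end{equation*}
Bufetov, Klimenko and Series \cite{BKS} proved that $\bS_{2n}(f)$ converges almost surely for Fuchsian groups with suitable geometric generators, by constructing a self-inverse Markov coding. They raised the question of going further. We show that convergence needs neither a coding nor hyperbolicity. It follows from a single counting condition on the Cayley graph.

Say that $g\in S(n)$ \emph{has a detour} if there are a geodesic from $e$ to $g$ and a path from $e$ to $g$ of length at most $10n$ whose distance from the midpoint of that geodesic exceeds $n/20$. Let $\Delta(n)\subset S(n)$ be the set of such elements, and let $\lambda=\lim\#S(n)^{1/n}$.

\begin{asm}\label{asm}
We have $\lambda>1$ and $\limsup_{n\to\infty}\#\Delta(n)^{1/n}<\lambda$.
\end{asm}

For a subgroup $H\le G$, let $\I_H$ be the sigma-algebra of $H$-invariant subsets of $X$.

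\begin{introthm}\label{thm:main}
Suppose that $(G,G_0)$ satisfies Assumption~\ref{asm}. Then there are an integer $d\ge1$ and a characteristic subgroup $G_*\le G$ of finite index with the following properties. For every measure-preserving action of $G$, every $1<p<\infty$ and every $f\in L^p(X,\mu)$:
\begin{enumerate}[label={(\roman*)}]
\item $\|\sup_n|\bS_n(f)|\|_p\le C_p\|f\|_p$, where $C_p$ depends only on $G,G_0,p$;
\item for each $r$, the sequence $\bS_{dn+r}(f)$ converges almost surely and in $L^p$ to a $G_*$-invariant function.
\end{enumerate}
Moreover, $\#S(dn+r)/\lambda^{dn+r}$ has a finite positive limit for each $r$.
\end{introthm}

Thus the whole sequence $\bS_n(f)$ converges to $\int f\,d\mu$ if $G_*$ acts ergodically, for instance if the action is weakly mixing. If $G$ has no proper subgroup of finite index, it converges to $\EE(f|\I_G)$ for every action. The last assertion of the theorem carries all these statements over to averages on balls.

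Neither $d$ nor $G_*$ can be dropped. Parity already matters for the free group $F_2$. For $F_2\times\ZZ/3\ZZ$ with the union of the usual generators, the spheres project to the distribution $(\frac35,\frac15,\frac15)$ on the finite factor.

Our principal application is to the free Burnside group $\mathbf B(k,N)$ of rank $k$ and exponent $N$. An infinite torsion group has no geodesic Markov coding, since a loop in the automaton would give an element of infinite order.

\begin{introthm}\label{thm:burnside}
Let $k\ge2$, let $N$ be odd and sufficiently large in terms of $k$, and give $G=\mathbf B(k,N)$ its free generators and their inverses. Then Assumption~\ref{asm} holds. For every measure-preserving action of $G$ and every $f\in L^p(X,\mu)$, $1<p<\infty$,
\begin{equation*}
\bS_n(f)\to\EE(f|\I_G)\quad\text{almost surely and in $L^p$}.
\end{equation*}
\end{introthm}

There is also a sufficient condition for Assumption~\ref{asm} that does not involve the generators. The terminology is recalled in Section~\ref{sec:cones}.

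\begin{introthm}\label{thm:cones}
Let $G$ be a finitely generated group of exponential growth. Suppose that each asymptotic cone of $G$ is tree-graded with respect to a, possibly empty, family of locally compact pieces. Then Assumption~\ref{asm} holds for every finite symmetric generating set of $G$.
\end{introthm}

Ol'shanskii, Osin and Sapir \cite[Theorems 4.17 and 4.26]{OOS} constructed groups, not virtually cyclic, in which every nontrivial proper subgroup is infinite cyclic and every asymptotic cone is a tree or is tree-graded with respect to circles. These Tarski monsters arise as quotients of a non-cyclic torsion-free hyperbolic group. If that group has property (T), the quotient is non-amenable and so has exponential growth. It has no proper subgroup of finite index. Hence we obtain the following.

\begin{cor}
There is a finitely generated non-cyclic torsion-free group, all of whose proper subgroups are cyclic, for which $\bS_n(f)\to\EE(f|\I_G)$ almost surely for every finite symmetric generating set, every measure-preserving action and every $f\in L^p$, $p>1$.
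\end{cor}

Theorem~\ref{thm:cones} also covers non-elementary hyperbolic groups and, by \cite{DS}, groups of exponential growth that are hyperbolic relative to virtually nilpotent subgroups. For hyperbolic groups, the maximal inequality of \cite{BN} extends the almost sure convergence to $L\log L$. We do not prove this endpoint in general, and we do not treat other generating sets of Burnside groups. For the groups considered in \cite{BKS}, the theorem proved there is more precise than Theorem~\ref{thm:main}, since it gives $d=2$ and an explicit limit.

Here is the idea of the proof. Assumption~\ref{asm} concerns distances comparable with $n$. Applied at all dyadic scales, it shows that every geodesic between two independent random points passes within a \emph{bounded} distance of the identity, with high probability. We replace the finite automaton by a compact space of states, each of which records how lengths and the shortlex order look near a distant point. A long random word is then a bottleneck: however many states we feed into it, only boundedly many can be distinguished at its far end. This forces the tail sigma-algebra of the transfer operator to be essentially finite. Two independent random directions are used to show that it is periodic in time. This step takes over the role that reversibility plays in \cite{Buf,BKS}.

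\subsection{Organization of the paper}
Section~\ref{sec:defs} fixes notation. In Section~\ref{sec:geod} we prove the statement about random geodesics and deduce that $\#S(n)$ is comparable with $\lambda^n$. Section~\ref{sec:states} introduces the space of states and its conformal measure, and Section~\ref{sec:max} contains the maximal inequality. The tail sigma-algebra is determined in Section~\ref{sec:tail}, which is the core of the argument. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. Sections~\ref{sec:burnside} and~\ref{sec:cones} prove Theorems~\ref{thm:burnside} and~\ref{thm:cones} and are independent of each other.

\subsection{Historical remarks}
The subject begins with the equidistribution theorem of Arnold and Krylov \cite{AK} and with Guivarc'h's mean ergodic theorem for free groups \cite{Gui}. Pointwise convergence for free groups is due to Nevo \cite{Nevo} in $L^2$, to Nevo and Stein \cite{NS} in $L^p$, and to Bufetov \cite{Buf} in $L\log L$. Tao \cite{Tao} showed that it fails in $L^1$, so $p=1$ is not allowed in Theorem~\ref{thm:main}. The survey \cite{NevoSurvey} discusses the problem for general groups.

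For arbitrary word metrics on hyperbolic groups, convergence in the Ces\`aro sense was studied by Fujiwara and Nevo \cite{FN} and established in \cite{BKK,PS,BN}. Bowen and Nevo \cite{BN} also proved the maximal inequality for balls and, under a hypothesis on the horofunction boundary, pointwise convergence for certain non-uniform measures on spherical shells. The paper \cite{BKS} removed the Ces\`aro averaging for Fuchsian groups. We know of no earlier pointwise theorem for word spheres, valid for all actions, in a non-amenable group without free subgroups.

Several of our tools come from this literature. Passing through the tail sigma-algebra, and upgrading mean convergence by a maximal inequality, is the scheme of \cite{Buf,BKS}. The covering argument along horospheres in Section~\ref{sec:max} follows \cite{BN}. Our conformal measure is the Patterson--Sullivan construction, used for word metrics by Coornaert \cite{Coo} and on horofunction boundaries by Coulon \cite{CouPS}. Our states and rays are close to the horofunctions and gradient lines of Coornaert and Papadopoulos \cite{CP}. The differential inequality in Section~\ref{sec:geod} is modelled on the bubble argument for self-avoiding walks \cite{MS}. Statistical forms of hyperbolicity were introduced in \cite{DLM}. For growth estimates and genericity in the presence of contracting or loxodromic elements, see \cite{Yang,DY}. The input on Burnside groups comes from Ol'shanskii \cite{Ol} and Coulon \cite{Cou}.

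\section{Definitions and notation}\label{sec:defs}

We put $\dist(g,h)=|g^{-1}h|$ and $B(t)=\{g:|g|\le t\}$ for real $t\ge0$. Since $\#S(n)$ is submultiplicative and $\lambda>1$,
\begin{equation}\label{eq:fekete}
\#S(n)\ge\lambda^n,\qquad \#B(t)=\lambda^{t+o(t)}.
\end{equation}
Note that $\Delta(n)^{-1}=\Delta(n)$. The vertices of a geodesic $\gq$ are written $\gq(t)$, $0\le t\le|\gq|$. A \emph{dyadic} number is a power of two.

Order $G_0$. The \emph{normal form} of $g$ is the lexicographically first shortest word for $g$, and the \emph{normal path} of $g$ is the corresponding geodesic from $e$. Subwords of normal forms are normal forms. The \emph{shortlex order} $\prec$ on $G$ compares first the lengths and then the normal forms. If $k\le|y|$, the least element of $yB(k)$ is the prefix of $y$ of length $|y|-k$.

Let $\sigma_n$ be the uniform probability measure on $S(n)$, and let
\begin{equation*}
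\beta_n=\lambda^{-n}\sum_{g\in S(n)}\delta_g .
\end{equation*}
For a function $f$ on $X$ put $(gf)(x)=f(g^{-1}x)$. A finite measure $\alpha$ on $G$ acts by $\alpha f=\sum_g\alpha(g)\,gf$, and $\|\alpha\|$ is its total variation. Spheres are symmetric, so $\bS_n(f)=\sigma_nf$.

A family of probability measures $P_i$ is \emph{uniformly absolutely continuous} with respect to a family $Q_i$ if for every $\eps>0$ there is $\theta>0$, independent of $i$, such that $Q_i(E)<\theta$ implies $P_i(E)<\eps$.

Assumption~\ref{asm} is in force in Sections~\ref{sec:geod}--\ref{sec:proof}. The letters $C,c$ denote positive constants that may change from line to line.

\section{Structure of typical geodesics}\label{sec:geod}

\subsection{Clean geodesics}
The following notions depend on a dyadic parameter $L_0\ge2$.

\begin{definition}
A geodesic $\gq$ starting at $e$ is \emph{clean} if $\gq(L)\notin\Delta(L)$ for all dyadic $L\in[L_0,|\gq|]$. Two geodesics $\gp,\gq$ starting at $e$ are \emph{separated} if
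\begin{equation*}
\dist(\gp(s),\gq(t))>0.3\max(s,t)\quad\text{whenever }\max(s,t)\ge L_0/2 .
\end{equation*}
\end{definition}

\begin{lemma}\label{lem:visible}
Let $\gp,\gq$ be clean and separated, and let $R\le\min(|\gp|,|\gq|)/20$. Let $\gr$ be a geodesic joining a point within $R$ of the end of $\gp$ to a point within $R$ of the end of $\gq$. Then $\gr$ passes within $L/20$ of $\gq(L/2)$ for every dyadic $L\in[L_0,|\gq|]$, and likewise for $\gp$. In particular, $\gr$ meets $B(2L_0)$.
\end{lemma}

\begin{proof}
We use downward induction on $L$, for $\gp$ and $\gq$ together. By symmetry it suffices to treat $\gq$. Put $a=L$ if $|\gp|\ge2L$ and $a=|\gp|$ otherwise. Define $b$ from $\gq$ in the same way. Both $\gp(a)$ and $\gq(b)$ lie within $L/10$ of $\gr$: this is the inductive hypothesis for $2L$ in the first case, and it follows from the bound on $R$ in the second.

Form a path of five pieces. Follow $\gp$ to $\gp(a)$, cross to $\gr$ by a segment of length at most $L/10$, follow $\gr$, cross to $\gq(b)$ by another such segment, and return along $\gq$ to $\gq(L)$. The piece on $\gr$ is geodesic, so its length is at most $4L+L/5$. The total length is less than $10L$. Since $\gq(L)\notin\Delta(L)$, the path comes within $L/20$ of $\gq(L/2)$.

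The first two pieces do not, because $\gp$ is at distance more than $0.15L$ from $\gq(L/2)$. The last two do not, because they stay at distance at least $0.9L$ from $e$. So the piece on $\gr$ does, and the induction is complete.

For the last assertion take $L=L_0$. If $|\gq|<L_0$, an end of $\gr$ already lies in $B(2L_0)$.
\end{proof}

Call a random geodesic $\gq$ from $e$ \emph{$A$-spread} if $\PP(|\gq|\ge t,\ \gq(t)=g)\le A\lambda^{-t}$ for all $t$ and $g$. Put
\begin{equation}\label{eq:eps}
\epsilon(L_0)=\sum_{L\ge L_0}\#\Delta(L)\lambda^{-L}+\sum_{M\ge L_0/2}(2M+1)\,\#B(0.3M)\,\lambda^{-0.7M}.
\end{equation}
By Assumption~\ref{asm} and \eqref{eq:fekete}, $\epsilon(L_0)\to0$ as $L_0\to\infty$.

\begin{lemma}\label{lem:spread}
Let $\gp$ be a fixed geodesic from $e$. An $A$-spread geodesic $\gq$ is clean and separated from $\gp$ with probability at least $1-A\epsilon(L_0)$.
\end{lemma}

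\begin{proof}
The first sum in \eqref{eq:eps} accounts for cleanness. If $\dist(\gp(s),\gq(t))\le0.3M$ with $M=\max(s,t)$, then $t\ge0.7M$ and $\gq(t)\in\gp(s)B(0.3M)$. There are at most $2M+1$ pairs $(s,t)$ for each $M$, which gives the second sum.
\end{proof}

\subsection{Growth of spheres}

\begin{prop}\label{prop:growth}
There is $C_0$ such that $\lambda^n\le\#S(n)\le C_0\lambda^n$ for all $n$.
\end{prop}

\begin{proof}
For $s>\log\lambda$ put $\mathcal P(s)=\sum_g\exp(-s|g|)$, and choose $g$ with probability $\exp(-s|g|)/\mathcal P(s)$. The elements with a given prefix of length $t$ have total probability at most $\exp(-st)$. So the normal path of $g$ is $1$-spread.

Take $L_0$ with $\epsilon(L_0)\le1/4$ and put $A=\#B(2L_0)$. For two independent such elements $g,h$, Lemmas~\ref{lem:visible} and~\ref{lem:spread} show that with probability at least $1/2$ every geodesic from $g$ to $h$ meets $B(2L_0)$. In that event $g^{-1}$ is within $2L_0$ of the normal path of $u=g^{-1}h$. Each $u$ therefore comes from at most $A(|u|+1)$ such pairs, and
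\begin{equation*}
\tfrac12\mathcal P(s)^2\le A\sum_u(|u|+1)\exp(-s|u|)=A\bigl(\mathcal P(s)-\mathcal P'(s)\bigr).
\end{equation*}
Thus $w=1/\mathcal P>0$ satisfies $w+w'\ge1/(2A)$. Integrating gives $\mathcal P(\log\lambda+1/n)\le4An$ for $n\ge1$. With $s_j=\#S(j)\lambda^{-j}$ we obtain $\sum_{j=0}^ns_j\le12An$.

Finally, $s_n\le s_js_{n-j}$ implies $\sqrt{s_n}\le(s_j+s_{n-j})/2$. Averaging over $j$ gives $s_n\le C_0:=(12A)^2$.
\end{proof}

Two consequences will be used repeatedly. The normal path of a uniform element of $S(n)$ is $C_0$-spread. If a uniform element of $S(a+b)$ is cut into its prefix of length $a$ and its suffix of length $b$, the law of this pair is at most $C_0^2\,\sigma_a\times\sigma_b$.

\begin{cor}\label{cor:bottleneck}
There is $D_0$ with the following property. For all large $m$ and at least $95$ per cent of the elements $h\in S(m)$, every geodesic from $B(m/50)$ to $hB(m/50)$ meets $h_1B(D_0)$, where $h_1$ is the prefix of $h$ of length $\lfloor m/2\rfloor$.
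\end{cor}

\begin{proof}
Write $h=h_1h_2$. The normal paths of $h_1^{-1}$ and $h_2$ are clean and separated with probability at least $1-2C_0^3\epsilon(L_0)$. Choose $L_0$ so that this is at least $0.95$, apply Lemma~\ref{lem:visible}, and put $D_0=2L_0$.
\end{proof}

\section{The space of states}\label{sec:states}

\subsection{States and rays}
For $g\in G$ let $\omega_g$ be the pair formed by the function $b_g(x)=|gx|-|g|$ and the order $x\prec_gy\iff gx\prec gy$. Let $\overline\Omega$ be the closure of $\{\omega_g\}$ under pointwise convergence. It is compact and metrizable, and we call its points $\omega=(b_\omega,\prec_\omega)$ \emph{states}. Let $\Omega\subset\overline\Omega$ be the closed set of limits of sequences $\omega_g$ with $|g|\to\infty$.

The group acts continuously on the right by
\begin{equation*}
b_{\omega a}(x)=b_\omega(ax)-b_\omega(a),\qquad x\prec_{\omega a}y\iff ax\prec_\omega ay,
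\end{equation*}
so that $\omega_ga=\omega_{ga}$. The \emph{$R$-type} of a state is its restriction to $B(R)$. The $R$-types form a finite partition of $\overline\Omega$ into clopen sets, and these partitions generate the topology.

Let $y^{(k)}=y^{(k)}_\omega$ be the $\prec_\omega$-least element of $yB(k)$. The sequence $(y^{(k)})_{k\ge0}$ is the \emph{$\omega$-ray} from $y$. For $\omega=\omega_g$ it runs backwards along the normal form from $y$ to $g^{-1}$ and then stays there. Hence for $\omega\in\Omega$ it is a geodesic ray along which $b_\omega$ drops by one at each step. In all cases
\begin{equation*}
(y^{(k)})^{(l)}=y^{(k+l)},\qquad (ay)^{(k)}_\omega=a\,y^{(k)}_{\omega a}.
\end{equation*}

\begin{definition}
A pair $(\omega,h)\in\overline\Omega\times S(m)$ is \emph{$(D,R)$-good} if the $\omega$-ray from every point of $hB(R)$ meets $B(D)$.
\end{definition}

For such a pair, the ray from $h$ first meets $B(D)$ at a time between $m-D$ and $m+D$. Therefore
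\begin{equation}\label{eq:good}
h^{(m)}\in B(2D),\qquad m-2D\le b_\omega(h)\le m .
\end{equation}

\begin{lemma}\label{lem:types}
Let $\omega,\omega'\in\Omega$ have the same $2D$-type, and let $|h|\ge R+2D$. If $(\omega,h)$ and $(\omega',h)$ are $(D,R)$-good, then $\omega h$ and $\omega'h$ have the same $R$-type.
\end{lemma}

\begin{proof}
For $y\in hB(R)$ we have $b_\omega(y)=\min_{z\in B(D)}(b_\omega(z)+\dist(z,y))\ge0$. Let $z(y)$ be the vertex of the ray from $y$ at which $b_\omega=0$. It lies in $B(2D)$, so it is the least element of $yB(b_\omega(y))\cap B(2D)$. Thus $b_\omega(y)$ and $z(y)$ are determined by the $2D$-type.

Two points of $hB(R)$ are ordered by comparing first $b_\omega(y)$, then $z(y)$ in the order $\prec_\omega$, and then $z(y)^{-1}y$ in the shortlex order. Indeed, this is so for the states $\omega_g$, and it passes to limits. Hence the order on $hB(R)$ is determined as well.
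\end{proof}

\subsection{The conformal measure}
Fix a weak limit point $\nu$, as $n\to\infty$, of the probability measures proportional to $\sum_{|g|\le n}\lambda^{-|g|}\delta_{\omega_g}$. Each sphere contributes a mass between $1$ and $C_0$ to this sum. It follows that $\nu$ is carried by $\Omega$ and that
\begin{equation}\label{eq:conformal}
\nu(Ea)=\int_E\lambda^{-b_\omega(a)}\,d\nu(\omega),\qquad a\in G.
\end{equation}

\begin{lemma}\label{lem:nu-good}
If $h$ is the end of a clean geodesic and $|h|\ge20R$, then $(\omega,h)$ is $(2L_0,R)$-good for all $\omega$ outside a set of $\nu$-measure at most $C_0\epsilon(L_0)$. Consequently, for $m\ge20R$,
\begin{equation}\label{eq:notgood}
(\nu\times\sigma_m)\{(\omega,h)\text{ is not $(2L_0,R)$-good}\}\le2C_0\epsilon(L_0).
\end{equation}
\end{lemma}

\begin{proof}
Let $g$ be uniform in $S(n)$ with $n\ge20R$. With probability at least $1-C_0\epsilon(L_0)$, the normal path of $g^{-1}$ is clean and separated from the given geodesic. Then $(\omega_g,h)$ is $(2L_0,R)$-good by Lemma~\ref{lem:visible}. For fixed $h$, goodness is a clopen condition on the state, so the bound passes to $\nu$. The second claim follows from Lemma~\ref{lem:spread}.
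\end{proof}

Call a family of random pairs $(\omega,h)\in\Omega\times S(m)$, in which $m$ may vary, \emph{admissible} if their laws are uniformly absolutely continuous with respect to the measures $\nu\times\sigma_m$. By \eqref{eq:notgood}, for large $D$ the pairs of an admissible family are $(D,R)$-good with probability as close to one as we wish, uniformly in $R$ and $m\ge20R$.

\begin{lemma}\label{lem:ac}
For every measurable $F\ge0$ on $\Omega$,
\begin{equation}\label{eq:push}
\lambda^{-m}\sum_{h\in S(m)}\int_{\{(\omega,h)\text{ is $(D,0)$-good}\}}F(\omega h)\,d\nu(\omega)\le\#B(2D)\int F\,d\nu .
\end{equation}
For an admissible family, the laws of $\omega h$ are uniformly absolutely continuous with respect to $\nu$.
\end{lemma}

\begin{proof}
Substitute $\omega'=\omega h$. By \eqref{eq:conformal}, $\lambda^{-m}d\nu(\omega)\le d\nu(\omega')$. By \eqref{eq:good}, $h^{-1}\in e^{(m)}_{\omega'}B(2D)$, which leaves at most $\#B(2D)$ values of $h$ for each $\omega'$. This proves \eqref{eq:push}. Together with \eqref{eq:notgood} it gives the second claim for the laws $\nu\times\sigma_m$, and hence for every admissible family.
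\end{proof}

\section{The maximal inequality}\label{sec:max}

Put $Z=\Omega\times X$ and $\rho=\nu\times\mu$. For $z=(\omega,x)$ put $za=(\omega a,a^{-1}x)$. Then $\rho$ satisfies the analogue of \eqref{eq:conformal}.

\subsection{Averages along horospheres}

\begin{lemma}\label{lem:vitali}
Fix $D$ and define
\begin{equation*}
U_n(\omega)=\{y\in G:\dist(y^{(n)},e^{(n)})\le D\},\qquad A_nF(z)=\lambda^{-n}\sum_{y\in U_n(\omega)}F(zy).
\end{equation*}
Then $F\mapsto\sup_n|A_nF|$ is bounded on $L^p(Z,\rho)$ for $p>1$, uniformly in the action.
\end{lemma}

\begin{proof}
Since $U_n(\omega)\subset e^{(n)}B(n+D)$, Proposition~\ref{prop:growth} gives the bound on $L^\infty$. By interpolation it remains to prove weak type $(1,1)$. Multiplying $X$ by a Bernoulli shift, we may assume that the action is free.

Let $F\ge0$, $t>0$ and $E=\{\max_{n\le N}A_nF>t\}$. For $z\in E$ let $n(z)$ be the first index with $A_nF(z)>t$, and put $W(z)=zU_{n(z)}(\omega)$. Join two points of $E$ when their sets $W$ meet. This Borel graph has bounded degree, so it has a finite Borel colouring \cite{KST}. Select points greedily, in decreasing order of $n(z)$ and one colour at a time. We obtain a measurable set $E'\subset E$ such that the sets $W(z)$, $z\in E'$, are disjoint, and each $W(z')$ with $z'\in E$ meets some $W(z)$ with $z\in E'$ and $n(z)\ge n(z')$.

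For such $z,z'$ write $z'=za$, $n=n(z)$, $k=n(z')$, and let $zy$ be a common point. In the state $\omega$ of $z$ we have $\dist(a^{(k)},y^{(k)})\le D$ and $\dist(y^{(n)},e^{(n)})\le D$. Hence
\begin{equation*}
\dist(a,e^{(n)})\le k+D+(n-k)+D,\qquad|b_\omega(a)|\le2D .
\end{equation*}
So there are at most $C\lambda^{n(z)}$ possible $a$ for each $z\in E'$. Also $|b_\omega|\le D$ on $U_n(\omega)$. Two applications of \eqref{eq:conformal}, the second using disjointness, give
\begin{equation*}
\rho(E)\le C\int_{E'}\lambda^{n(z)}d\rho\le\frac Ct\int_{E'}\sum_{y\in U_{n(z)}(\omega)}F(zy)\,d\rho\le\frac Ct\int F\,d\rho .
\end{equation*}
The constants do not depend on $N$.
\end{proof}

For the rest of the section fix $L_0$ with $C_0\epsilon(L_0)\le1/4$. Let $S'(n)\subset S(n)$ consist of the ends of clean geodesics, and put
\begin{equation*}
\chi_n=\lambda^{-2n}\sum_{g,h\in S'(n)}\delta_{g^{-1}h}.
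\end{equation*}

\begin{lemma}\label{lem:chi}
The operator $f\mapsto\sup_n|\chi_nf|$ is bounded on $L^p(X,\mu)$ for $p>1$, uniformly in the action.
\end{lemma}

\begin{proof}
Let $f\ge0$, $F(\omega,x)=f(x)$ and $D=2L_0$. Define $U_n,A_n$ with the parameter $4D$. Given $g,h\in S'(n)$, Lemma~\ref{lem:nu-good} shows that both $(\omega,g)$ and $(\omega,h)$ are $(D,0)$-good for a set of $\omega$ of measure at least $1/2$. For these $\omega$, \eqref{eq:good} gives $g^{-1}h\in U_n(\omega g)$. Summing over $h$ and then applying \eqref{eq:push} to the sum over $g$, we find
\begin{equation*}
\chi_nf(x)\le2\,\#B(2D)\int_\Omega A_nF(\omega,x)\,d\nu(\omega).
\end{equation*}
Now apply Lemma~\ref{lem:vitali}.
\end{proof}

\subsection{Decomposition of the sphere}
A typical geodesic need not be clean as seen from its midpoint. We therefore move the point of view until it is.

\begin{prop}\label{prop:max}
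The operator $f\mapsto\sup_n|\beta_nf|$ is bounded on $L^p(X,\mu)$ for $p>1$, uniformly in the action.
\end{prop}

\begin{proof}
An \emph{obstacle} in the normal form of $w\in S(n)$ is a subword of dyadic length $L\ge L_0$ that represents an element of $\Delta(L)$. A position $t\in\{0,\dots,n\}$ is \emph{free} if no obstacle begins or ends there. Put $t_k=\lceil n/2\rceil+k^2$ for $k\ge0$. Let $\beta_{n,k}$ be the restriction of $\beta_n$ to those $w$ for which $t_k$ is the first free position in this sequence. Let $\beta_{n,\infty}$ be the remainder.

If $t_k$ is free, then $w=ug^{-1}h$ with $g,h\in S'(n-t_k)$ and $|u|=2t_k-n\in\{2k^2,2k^2+1\}$. Hence
\begin{equation*}
\beta_{n,k}\le(\beta_{2k^2}+\beta_{2k^2+1})*\chi_{n-t_k}.
\end{equation*}
The first factor is independent of $n$ and has mass at most $2C_0$. By Lemma~\ref{lem:chi}, the operators $M_kf=\sup_n|\beta_{n,k}f|$ are bounded on $L^q$, uniformly in $k$, for each $q>1$.

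Next suppose $t_k\le n$. We bound the $\beta_n$-mass of the elements for which none of $t_0,\dots,t_k$ is free. Consider the positions $t_i$ with $k/2\le i\le k$. There are $j\ge k/2$ of them, and they are more than $k$ apart. The elements having an obstacle longer than $k/2$ at one of these positions have mass at most
\begin{equation*}
2(k+1)C_0^2\sum_{L>k/2}\#\Delta(L)\lambda^{-L}.
\end{equation*}
Each of the other elements has $j$ disjoint obstacles, one at each position. Counting the $j+1$ remaining subwords by Proposition~\ref{prop:growth}, we bound their mass by $C_0^{j+1}(2\epsilon(L_0))^j\le C_02^{-j}$. It follows that
\begin{equation*}
\|\beta_{n,k}\|\le C\exp(-ck),\qquad\|\beta_{n,\infty}\|\le C\exp(-c\sqrt n).
\end{equation*}

Choose $1<q<p$. Interpolation between $L^q$ and $L^\infty$ shows that the $L^p$ norm of $M_k$ decays exponentially in $k$. The proposition follows from
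\begin{equation*}
\sup_n|\beta_nf|\le\sum_kM_kf+\sum_n\beta_{n,\infty}|f|.\qedhere
\end{equation*}
\end{proof}

\section{The transfer operator and its tail sigma-algebra}\label{sec:tail}

\subsection{The transfer operator}
Let $T$ move the base point one step along its ray: $T\omega=\omega e^{(1)}_\omega$ on $\Omega$, and $Tz=ze^{(1)}_\omega$ on $Z$. For a state $\omega$ define
\begin{equation*}
\alpha^\omega_m=\lambda^{-m}\sum_{h\in S(m),\ h^{(m)}=e}\delta_h\ \le\ \beta_m .
\end{equation*}
Then $\alpha_m^{\omega_e}=\beta_m$. For $\omega\in\Omega$, and also for $\omega=\omega_e$,
\begin{equation}\label{eq:cocycle}
\alpha^\omega_{m+k}=\sum_h\alpha^\omega_m(h)\,\delta_h*\alpha_k^{\omega h}.
\end{equation}
So the formula $\LL^mF(z)=\sum_h\alpha^\omega_m(h)F(zh)$ defines the powers of an operator $\LL$. By \eqref{eq:conformal},
\begin{equation}\label{eq:dual}
\int\LL F\cdot H\,d\rho=\int F\cdot(H\circ T)\,d\rho .
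\end{equation}
In particular, $\LL$ is a contraction of $L^1(\rho)$, and the map $(\omega,h)\mapsto\omega h$ carries the measure $\alpha_m^\omega(h)\,d\nu(\omega)$ to $\nu$.

Since $\LL^m1\le C_0$, the Ces\`aro means of $\LL^m1$ have a weak-$*$ limit point $\varphi\in L^\infty(\Omega,\nu)$, and $\LL\varphi=\varphi$. Thus $\bar\nu=\varphi\nu$ and $\bar\rho=\varphi\rho$ are $T$-invariant probability measures. They agree with $\nu$ and $\rho$ on $G$-invariant sets.

The set $\Omega_+=\{\varphi>0\}$ is forward invariant modulo null sets. Hence the numbers $\nu(T^{-m}(\Omega\setminus\Omega_+))=\int_{\Omega\setminus\Omega_+}\LL^m1\,d\nu$ decrease. Their Ces\`aro means have zero as a limit point. Therefore \emph{almost every $T$-orbit eventually stays in $\Omega_+$}.

\subsection{Merging of states}
Let $K$ be the number of $2D_0$-types, with $D_0$ from Corollary~\ref{cor:bottleneck}. The point of the next statement is that $K$ depends neither on the number of states nor on the precision.

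\begin{prop}\label{prop:merge}
Let $\Psi$ be a measurable map from $\Omega$ to a separable metric space, and let $\theta>0$. Let $\omega_1,\dots,\omega_k$ be random states whose laws are absolutely continuous with respect to $\nu$, and let $h$ be uniform in $S(m)$ and independent of them. For all large $m$, with probability at least $0.9$ the points $\Psi(\omega_ih)$ can be covered by $K$ sets of diameter at most $\theta$.
\end{prop}

\begin{proof}
The pairs $(\omega_i,h)$ form an admissible family. By Lusin's theorem and Lemma~\ref{lem:ac}, there is a compact set on which $\Psi$ is continuous and which, for every $m$, contains all the $\omega_ih$ with probability at least $0.98$. Choose $R$ so that states in this set with the same $R$-type have images within $\theta$. Choose $D$ so that for $m\ge20R$ all the pairs $(\omega_i,h)$ are $(D,R)$-good with probability at least $0.98$.

Let $m$ be large. With probability at least $0.9$, both events occur and $h=h_1h_2$ satisfies the conclusion of Corollary~\ref{cor:bottleneck}. Every $\omega_i$-ray from $hB(R)$ then reaches $B(D)\subset B(m/50)$, so it meets $h_1B(D_0)$. That is, $(\omega_ih_1,h_2)$ is $(D_0,R)$-good. By Lemma~\ref{lem:types}, the $R$-type of $\omega_ih$ is determined by the $2D_0$-type of $\omega_ih_1$. So at most $K$ different $R$-types occur.
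\end{proof}

In particular, \emph{the action of $G$ on $(\Omega,\nu)$ has at most $K$ ergodic components}. Otherwise take the $\omega_i$ in $K+1$ disjoint invariant sets of positive measure, and let $\Psi=i$ on the $i$th set.

Two $\omega$-rays that meet coincide from then on. Call the resulting equivalence classes of rays the \emph{tracks} of $\omega$.

\begin{lemma}\label{lem:tracks}
There is $M$ such that almost every $\omega$ has at most $M$ tracks.
\end{lemma}

\begin{proof}
Let $m\ge20R$. A state $\omega'$ with law $\nu$ can be written as $\omega h$, where $(\omega,h)$ has the law $\alpha_m^\omega(h)\,d\nu(\omega)\le C_0\,\nu\times\sigma_m$. If this pair is $(2L_0,R)$-good, all $\omega'$-rays from $B(R)$ meet $h^{-1}B(2L_0)$, so they belong to at most $\#B(2L_0)$ tracks. By \eqref{eq:notgood} this fails with probability at most $2C_0^2\epsilon(L_0)$.

Letting $R\to\infty$ and then $L_0\to\infty$, we see that the number of tracks is almost surely finite. It is a $G$-invariant function, and there are finitely many ergodic components, so it is essentially bounded.
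\end{proof}

\subsection{Equivariant maps}

\begin{prop}\label{prop:rigid}
There is $d_0\ge1$ with the following property. Let $Y$ be a separable metric space with an isometric action of $G$, and let $V$ be a bi-Lipschitz bijection of $Y$ commuting with $G$. Suppose that a measurable map $\Psi\colon\Omega\to Y$ satisfies
\begin{equation}\label{eq:equiv}
\Psi(\omega a)=a^{-1}V^{b_\omega(a)}\Psi(\omega)
\end{equation}
for all $a\in G$ and almost all $\omega$. Then almost surely $V^{d_0}\Psi(\omega)=\Psi(\omega)$, and the $G$-orbit of $\Psi(\omega)$ meets at most $K$ orbits of $V$.
\end{prop}

\begin{proof}
Both conclusions define $G$-invariant sets of $\omega$. So it suffices to fix one of the finitely many ergodic components and prove that each conclusion holds there with positive probability, with $d_0$ independent of $Y,V,\Psi$. Let $\omega$ have the law $\bar\nu$ conditioned on this component.

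Fix $R$ and $\theta>0$. Apply Proposition~\ref{prop:merge} to the states $\omega x^{-1}$, $x\in B(R)$, and use \eqref{eq:equiv}. For large $m$ and an independent uniform $h\in S(m)$, the following holds with probability at least $0.9$:
\begin{equation}\label{eq:cover}
\begin{gathered}
\text{the points }xV^{b_\omega(x^{-1}h)}\Psi(\omega),\quad x\in B(R),\\
\text{can be covered by $K$ sets of diameter at most $\theta$.}
\end{gathered}
\end{equation}

\smallskip
\noindent\textit{Step 1.} Let $h'$ be a further independent uniform element of $S(m)$, and let $x_t$ be the prefix of $h$ of length $t$. We claim that the random variables
\begin{equation}\label{eq:tight}
b_\omega(x_t^{-1}h)-(m-t),\qquad b_\omega(x_t^{-1}h')-(m+t)
\end{equation}
are tight, uniformly in $0\le t\le m$.

The pairs $(\omega,x_t^{-1}h)$ and $(\omega,x_t^{-1})$ have bounded densities, so they form admissible families. By Lemma~\ref{lem:ac} and the independence of $h'$, so do the pairs $(\omega x_t^{-1},h')$. The claim follows from \eqref{eq:good} and the identity $b_\omega(x_t^{-1}h')=b_\omega(x_t^{-1})+b_{\omega x_t^{-1}}(h')$.

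Choose an integer $J\ge1$ such that each variable in \eqref{eq:tight} exceeds $J$ in absolute value with probability at most $1/(20(K^2+1))$. This choice does not involve $Y,V,\Psi$.

\smallskip
\noindent\textit{Step 2.} Take $R=3JK^2$ and consider the $K^2+1$ times $t=0,3J,\dots,R$. For large $m$, with probability at least $0.7$ all the corresponding variables \eqref{eq:tight} lie in $[-J,J]$ and \eqref{eq:cover} holds for both $h$ and $h'$. In that event there are two of these times, $t<t'$, such that $x_t$ and $x_{t'}$ give points in a common set of the first cover and also in a common set of the second. With $y=V^m\Psi(\omega)$ this means
\begin{equation*}
\dist(x_tV^ay,\ x_{t'}V^{a'}y)\le\theta,\qquad\dist(x_tV^cy,\ x_{t'}V^{c'}y)\le\theta,
\end{equation*}
where the integers $a,a',c,c'$ are within $J$ of $-t,-t',t,t'$ respectively.

Thus $x_ty$ is within $C\theta$ of both $x_{t'}V^{a'-a}y$ and $x_{t'}V^{c'-c}y$. Here $C$ depends only on $J$, $K$ and the Lipschitz constants of $V^{\pm1}$. Put $j=(c'-c)-(a'-a)$ and $J'=2R+4J$. Then
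\begin{equation*}
\dist(V^jy,y)\le C\theta,\qquad0<2(t'-t)-4J\le j\le J'.
\end{equation*}

Define the $G$-invariant function $\delta(y)=\min_{1\le j\le J'}\dist(V^jy,y)$. We have shown that $\delta(V^m\Psi(\omega))\le C\theta$ with probability at least $0.7$. By \eqref{eq:equiv}, $\delta(V^m\Psi(T^m\omega))=\delta(\Psi(\omega))$. Since $T$ preserves the law of $\omega$, we also have $\delta(\Psi(\omega))\le C\theta$ with probability at least $0.7$. Letting $\theta\to0$ gives the first conclusion, for any $d_0$ divisible by $J'!$.

\smallskip
\noindent\textit{Step 3.} Let $R$ be arbitrary. The set $\{xV^j\Psi(\omega):x\in B(R),\,j\in\ZZ\}$ is now known to be almost surely finite. For small $\theta$, its distinct points are more than $\theta$ apart with probability at least $0.9$. By \eqref{eq:cover}, the set $B(R)\Psi(\omega)$ meets at most $K$ orbits of $V$ with probability at least $0.8$. Letting $R\to\infty$ gives the second conclusion.
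\end{proof}

\subsection{Tail functions and mean convergence}
Put $d=M!\,d_0$, and let $G_*$ be the intersection of all subgroups of $G$ of index at most $MKd_0$. It is characteristic and of finite index. A \emph{tail function} is a real function on $(Z,\bar\rho)$ that has the form $H_n\circ T^n$ for every $n$.

\begin{prop}\label{prop:tail}
Every tail function $F$ satisfies $F\circ T^d=F$, and $F(\omega,\cdot)$ is $G_*$-invariant for $\bar\nu$-almost every $\omega$.
\end{prop}

\begin{proof}
After composing with an injective bounded function, assume $|F|\le1$. Composition with $T$ is a bijection on tail functions, because $T$ preserves $\bar\rho$. So there are tail functions $F_k$, $k\in\ZZ$, with $F_0=F$ and $F_{k+1}=F_k\circ T$. Almost every orbit enters $\Omega_+\times X$. Setting $F_k=F_{k-n}\circ T^n$ for large $n$, we extend the $F_k$ so that the same relation holds $\rho$-almost everywhere.

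Let $Y_0$ be the space of two-sided sequences $y=(y_k)$ in the unit ball of $L^2(X,\mu)$, with the metric $\sum_k2^{-|k|}\|y_k-y_k'\|_2$. The group acts on it isometrically and commutes with the bi-Lipschitz shift $(Vy)_k=y_{k-1}$. Put
\begin{equation*}
y(\omega)=(F_k(\omega,\cdot))_{k\in\ZZ},\qquad y(\omega,a)=aV^{-b_\omega(a)}y(\omega a).
\end{equation*}
The $k$th term of $y(\omega,a)$ is the function $x\mapsto F_{k+b_\omega(a)}(za)$, where $z=(\omega,x)$. Replacing $a$ by $a^{(1)}$ lowers $b_\omega(a)$ by one and replaces $za$ by $T(za)$. Hence $y(\omega,a)$ is constant along $\omega$-rays.

By Lemma~\ref{lem:tracks}, the set $\Psi(\omega)=\{y(\omega,a):a\in G\}$ has at most $M$ elements. Let $Y$ be the space of nonempty finite subsets of $Y_0$ with the Hausdorff metric. The map $\Psi\colon\Omega\to Y$ is measurable. It satisfies \eqref{eq:equiv}, because $y(\omega c,a)=c^{-1}V^{b_\omega(c)}y(\omega,ca)$.

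By Proposition~\ref{prop:rigid}, $V^{d_0}$ permutes $\Psi(\omega)$, and the $G$-orbit of $\Psi(\omega)$ has at most $Kd_0$ elements. Since $y(\omega)\in\Psi(\omega)$, it follows that $V^dy(\omega)=y(\omega)$ and that the stabilizer of $y(\omega)$ in $G$ has index at most $MKd_0$.
\end{proof}

\begin{cor}\label{cor:mean}
For every real $F\in L^1(Z,\rho)$ and every $r\ge0$, the sequence $\LL^{dn+r}F$ converges in $L^1(\rho)$ to $\varphi H_r$. Here $H_r$ is a tail function and $H_r\circ T^r=H_0$.
\end{cor}

\begin{proof}
Suppose first that $F$ vanishes outside $\Omega_+\times X$. Write $F=\varphi H$ and $\LL^nF=\varphi H^{(n)}$. By \eqref{eq:dual}, $H^{(n)}\circ T^n$ is the conditional expectation of $H$ given $T^n$, with respect to $\bar\rho$. By the reverse martingale theorem it converges in $L^1(\bar\rho)$ to a tail function $H_0$. Since $H_0\circ T^d=H_0$,
\begin{equation*}
\|H^{(dn)}-H_0\|_{L^1(\bar\rho)}=\|H^{(dn)}\circ T^{dn}-H_0\|_{L^1(\bar\rho)}\to0 .
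\end{equation*}
For general $F$, the part of $\LL^{dk}F$ outside $\Omega_+\times X$ tends to zero in $L^1$ as $k\to\infty$. As $\LL$ is a contraction, the case $r=0$ follows. Applying $\LL^r$ gives the rest.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Corollary~\ref{cor:mean} concerns almost every state of $\Omega$, whereas the spheres correspond to the single state $\omega_e$. The following equicontinuity property connects the two.

\begin{lemma}\label{lem:equicont}
For every $\eps>0$ there are $R$ and a closed set $\KK\subset\overline\Omega$ such that:
\begin{enumerate}[label={(\roman*)}]
\item $\sigma_n\{g:\omega_g\in\KK\}\ge1-\eps$ for all $n$, and $\nu(\KK)\ge1-\eps$;
\item $\|\alpha_m^\omega-\alpha_m^{\omega'}\|\le\eps$ for all $m$ and all $\omega,\omega'\in\KK$ of the same $R$-type.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $L_0$ with $2C_0^2\epsilon(L_0)\le\eps$, and put $R=4L_0$. Let $\KK$ be the closure of the set of $\omega_g$ for which the normal path of $g^{-1}$ is clean. Then (i) follows from Lemma~\ref{lem:spread} and the fact that $\KK$ is closed.

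Fix such a $g$. By Lemmas~\ref{lem:visible} and~\ref{lem:spread}, the pair $(\omega_g,h)$ is $(2L_0,0)$-good for all $h\in S(m)$ outside a set of $\beta_m$-mass at most $C_0^2\epsilon(L_0)$. For these $h$, \eqref{eq:good} shows that $h^{(m)}$ is the least element of $hB(m)\cap B(R)$, which depends only on the $R$-type. This proves (ii) for a dense subset of $\KK$. It extends to $\KK$ because $\alpha_m^\omega$ is locally constant in $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) is Proposition~\ref{prop:max}, since $\sigma_n\le\beta_n$. For part (ii), first let $f$ be real with $|f|\le1$. Given $\eps$, take $R,\KK$ from Lemma~\ref{lem:equicont}. Call the intersection of $\KK$ with an $R$-type a \emph{cell} if it has positive $\nu$-measure.

\smallskip
\noindent\textit{Step 1.} For a set $E$ with $\nu(E)>0$, let $\alpha_m^E$ be the average of $\alpha_m^\omega$ over $\omega\in E$. Regarding $f$ as a function on $Z$, we have $\LL^mf(\omega,\cdot)=\alpha_m^\omega f$. By Corollary~\ref{cor:mean} and boundedness, $\alpha^E_{dn+r}f$ converges in $L^2(\mu)$ to a function $f^E_r$. This function depends only on $r$ modulo $d$ and is $G_*$-invariant by Proposition~\ref{prop:tail}. We claim that the convergence also holds almost surely.

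Average \eqref{eq:cocycle} over $E$. For all pairs $(\omega,h)$ outside a set of $\alpha^\omega_m(h)\,d\nu(\omega)$-measure at most $\eps$, the state $\omega h$ lies in some cell $P$. Then $\|\alpha_k^{\omega h}-\alpha_k^P\|\le\eps$ for every $k$. Hence, for all $m,k,k'$,
\begin{equation*}
|\alpha^E_{m+k}f-\alpha^E_{m+k'}f|\le\frac{C\eps}{\nu(E)}+\beta_m\Bigl(\sum_P|\alpha_k^Pf-\alpha_{k'}^Pf|\Bigr).
\end{equation*}
Let $k,k'$ be multiples of $d$. Let $k'\to\infty$, and then take the upper limit in $m$. We obtain
\begin{equation*}
\limsup_{n\to\infty}|\alpha_n^Ef-f_n^E|\le\frac{C\eps}{\nu(E)}+\sup_m\beta_m\Bigl(\sum_P|\alpha_k^Pf-f_0^P|\Bigr)
\end{equation*}
almost surely. The sum is finite, so by Proposition~\ref{prop:max} the last term tends to zero in $L^2$ as $k\to\infty$. Since $\eps$ is arbitrary, the claim follows.

\smallskip
\noindent\textit{Step 2.} The $R$-types that contain no cell form a clopen set of $\nu$-measure at most $\eps$. By the construction of $\nu$, there is an $n$ for which at most a proportion $2\eps$ of the states $\omega_g$, $g\in S(n)$, lie in this set. So for all but a proportion $3\eps$ of the $g\in S(n)$, the state $\omega_g$ belongs to a cell $P(g)$. By \eqref{eq:cocycle} for $\omega_e$ and Lemma~\ref{lem:equicont},
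\begin{equation}\label{eq:final}
\Bigl|\beta_{n+m}f-\lambda^{-n}\sum_g g\bigl(\alpha_m^{P(g)}f\bigr)\Bigr|\le C\eps\qquad\text{for all }m,
\end{equation}
where the sum is over these $g$ and $C$ depends only on $C_0$.

By Step 1, the sum converges almost surely along each residue class of $m$. Its limits are $G_*$-invariant, since $G_*$ is normal. As $\eps$ is arbitrary, $\beta_{dn+r}f$ converges almost surely to a $G_*$-invariant function.

\smallskip
\noindent\textit{Step 3.} Taking $f=1$ shows that $\#S(dn+r)/\lambda^{dn+r}$ converges, and the limit lies in $[1,C_0]$. Dividing by this sequence gives (ii) for bounded $f$. Bounded functions are dense in $L^p$, so the maximal inequality extends almost sure convergence and the invariance of the limit to all $f\in L^p$. Convergence in $L^p$ follows by dominated convergence.
\end{proof}

\section{Proof of Theorem~\ref{thm:burnside}}\label{sec:burnside}

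Throughout this section $G=\mathbf B(k,N)$ with free generators $a_1,\dots,a_k$, where $k\ge2$ is fixed and $N$ is odd and large. We use two results from the literature. The first is that
\begin{equation}\label{eq:coulon}
\lambda\to2k-1\quad\text{as }N\to\infty,
\end{equation}
see \cite{Cou}. This implies that the girth of the Cayley graph tends to infinity, since forbidding a fixed subword lowers the growth rate of reduced words. The second is Ol'shanskii's form of Greendlinger's lemma, which we restate in the Cayley graph.

\subsection{Geodesic quadrilaterals}

\begin{lemma}\label{lem:olsh}
Let $\eps>0$ and let $N$ be large. Consider a geodesic quadrilateral, possibly with sides of length zero, whose label is nontrivial in the free group. One can choose subsegments of its sides, at most one on each side and of total length $\ell>0$, such that:
\begin{enumerate}[label={(\roman*)}]
\item in the cyclic order of the quadrilateral, the end of each chosen subsegment is within $\eps\ell$ of the start of the next;
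\item each chosen subsegment represents an element $uw^jv$ with $u,v,w\in B(\eps\ell)$ and $0\le j\le2\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the graded presentation of $G$ from \cite[\S\S18--19]{Ol}. Its auxiliary parameters $\beta,\gamma,\zeta$ may be taken arbitrarily small when $N$ is large \cite[\S15.1]{Ol}. A reduced diagram for the quadrilateral has positive rank and is an A-map \cite[Lemma 19.4]{Ol}.

By \cite[Corollary 16.1]{Ol}, it contains a cell, with label $w^N$ and perimeter $P=N|w|$, that has disjoint contiguity submaps to some of the four sides, with contiguity arcs of total length more than $(1-\gamma)P$ on the cell. The side arcs of these submaps are shorter than $\zeta P$ \cite[Lemma 15.3]{Ol}. An arc of length $t$ on the cell faces a subsegment of length at least $(1-\beta)t-2\zeta P$ on the quadrilateral \cite[Lemma 15.4 and Theorem 17.1]{Ol}.

Choose these subsegments. Then $\ell\ge P/2$. By planarity, consecutive ones are joined by paths of length at most $(\gamma+2\zeta)P$. Each represents an element $uw^jv$ with $j\le N$ and $|u|,|v|\le(\zeta+1/N)P$. This proves the lemma once the parameters are small enough.
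\end{proof}

Put $\kappa=10^{-8}$ and apply Lemma~\ref{lem:olsh} with $\eps=\kappa^2$. Call a geodesic of length $t$ \emph{nearly periodic} if it represents an element $uw^jv$ with $u,v,w\in B(\kappa t)$ and $0\le j\le2t/\kappa$. A chosen subsegment of length at least $\kappa\ell$ is nearly periodic.

\begin{lemma}\label{lem:contract}
Let $\gq$ be a geodesic of length $n$ with no nearly periodic subsegment of length at least $\kappa^2n$. Write $\eta(x)=\dist(x,\gq)$. Let $x_1,x_2$ be vertices with $\eta(x_i)\le5n$, and let $y_i$ be a point of $\gq$ nearest to $x_i$. If $\dist(x_1,x_2)\le(\eta(x_1)+\eta(x_2))/10$, then $\dist(y_1,y_2)\le120\kappa n$.
\end{lemma}

\begin{proof}
Assume $y_1\ne y_2$, fix geodesics $[x_i,y_i]$, and put $W=50\kappa n$. Among the pairs of vertices $z_i\in[x_i,y_i]$ satisfying
\begin{equation}\label{eq:pair}
\dist(z_1,z_2)\le H/10+W,\qquad H=\eta(z_1)+\eta(z_2),
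\end{equation}
choose one with $H$ minimal. Since $\dist(y_1,y_2)\le1.1H+W$, we are done if $H\le58\kappa n$.

Consider the quadrilateral with sides $\gc_1=[z_1,y_1]$, $\gq'=[y_1,y_2]\subset\gq$, $\gc_2=[y_2,z_2]$ and a geodesic $\gr=[z_2,z_1]$. Its perimeter is at most $22n$. The path $\gc_1\gq'\gc_2$ does not backtrack. So if the label of the quadrilateral is trivial in the free group, then $|\gr|\ge H$, and \eqref{eq:pair} gives $H\le58\kappa n$.

Otherwise take subsegments from Lemma~\ref{lem:olsh}. Each is geodesic, and its ends are joined by the other subsegments and at most four gaps. Hence each has length at most $(\frac12+2\eps)\ell$. Let $t$ be the length of the one on $\gq'$, with $t=0$ if there is none.

\smallskip
\noindent\textit{Case 1: $t\ge\kappa\ell$.} This subsegment is nearly periodic, so $t<\kappa^2n$ and $\ell<\kappa n$. Any two points of the chosen subsegments are within $\ell$ of each other.

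If a subsegment lies on $\gr$, then $H\le|\gr|+2\ell$, and \eqref{eq:pair} gives $H\le58\kappa n$. If there are subsegments on both $\gc_1$ and $\gc_2$, then $\dist(y_1,y_2)\le3\ell$. In the remaining case there are just two subsegments, on $\gq'$ and on one $\gc_i$. The latter has length at least $0.4\ell$, and both its ends are within $\eps\ell$ of $\gq$. This is impossible, since $\eta$ is monotone with slope one along $\gc_i$.

\smallskip
\noindent\textit{Case 2: $t<\kappa\ell$.} Discard the subsegment on $\gq'$, if there is one. The others have total length at least $(1-\kappa)\ell$, so there are at least two of them. The gaps between them are at most $2\kappa\ell\le W$.

If both $\gc_1$ and $\gc_2$ carry one, then their ends nearer to $\gq$ are within $W$ of each other. These ends satisfy \eqref{eq:pair} with a smaller $H$, because the two subsegments have positive total length. This is a contradiction.

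So the subsegments lie on $\gr$ and, say, on $\gc_1$, and each has length at least $0.4\ell$. Let $z_1'$ be the end nearer to $\gq$ of the one on $\gc_1$. It is at a distance $s\ge0.4\ell$ from $z_1$ and within $2\kappa\ell$ of $\gr$. Thus
\begin{equation*}
\dist(z_1',z_2)\le\dist(z_1,z_2)-s+4\kappa\ell\le\dist(z_1,z_2)-s/10 .
\end{equation*}
The pair $(z_1',z_2)$ satisfies \eqref{eq:pair} with $H-s$ in place of $H$, again a contradiction.
\end{proof}

\subsection{Checking Assumption~\ref{asm}}
Let $g\in\Delta(n)$ with $n\ge400$, and let $\gq$ be the geodesic in the definition of a detour. We claim that $\gq$ has a nearly periodic subsegment of length at least $\kappa^2n$.

Suppose not. Cut the detour into at most $8001$ steps of length at most $n/400$, and project the division points to nearest points of $\gq$. The intervals between consecutive projections cover $\gq$. Let $I$ be the segment of $\gq$ of length $n/20$ centred at the midpoint, and consider a step $x_1x_2$ whose interval meets $I$. If one of the two projections lies in $I$, the corresponding point has $\eta(x_i)\ge n/40$. Otherwise the interval contains $I$, and $\eta(x_1)+\eta(x_2)\ge n/20-n/400$. Lemma~\ref{lem:contract} applies in both cases. Hence $n/20\le8001\cdot120\kappa n$, which is false. The claim follows.

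Now $\#B(t)\le2(2k-1)^t$. So at most $Ct(2k-1)^{3\kappa t}$ elements are represented by nearly periodic geodesics of length $t\ge1$. Summing over the length and the position of the subsegment gives
\begin{equation}\label{eq:count}
\#\Delta(n)\le Cn^3(2k-1)^{(1-\kappa^2/2)n},\qquad n\ge400,
\end{equation}
with $C$ independent of $N$. By \eqref{eq:coulon}, Assumption~\ref{asm} holds for large $N$. Thus Theorem~\ref{thm:main} applies to $G$.

\subsection{Identification of the limit}
\noindent\textit{Step 1. One can take $D_0=0$.} By \eqref{eq:coulon} and \eqref{eq:count}, the quantity $\epsilon(L_0)$ in \eqref{eq:eps} tends to zero uniformly in large $N$. So the constant $C_0$ in Proposition~\ref{prop:growth}, and then the parameter $L_0$ in the proof of Corollary~\ref{cor:bottleneck}, can be chosen independently of $N$. For large $N$ the ball $B(2L_0)$ spans a tree.

In that proof, the normal paths $\gp,\gq$ of $h_1^{-1},h_2$ leave $e$ by different edges, since $|h|=|h_1|+|h_2|$. By Lemma~\ref{lem:visible}, the geodesic in question passes within $L_0/20$ of both $\gp(L_0/2)$ and $\gq(L_0/2)$. Between these two places it stays in the tree $B(2L_0)$, so it passes through $e$. Thus Corollary~\ref{cor:bottleneck} holds with $D_0=0$. Consequently $K=1$ and $\nu$ is ergodic.

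\smallskip
\noindent\textit{Step 2. One can take $M=1$.} Let $(\omega,h)$ have the law $\nu\times\sigma_m$, and fix $R$. The proof of Proposition~\ref{prop:merge} shows that for large $m$, with probability at least $0.9$, all $\omega h$-rays from $B(R)$ pass through one vertex. By Lemma~\ref{lem:ac}, the set of states whose rays from $B(R)$ lie in a single track has $\nu$-measure bounded below independently of $R$. Letting $R\to\infty$ and using ergodicity, we see that almost every state has one track.

\smallskip
\noindent\textit{Step 3.} Return to the proof of Proposition~\ref{prop:tail}. Now $\Psi(\omega)=\{y(\omega)\}$, and by Proposition~\ref{prop:rigid} the group preserves the finite $V$-orbit of $y(\omega)$. Since $G$ commutes with $V$, it acts on this cycle by rotations. So the stabilizer $H$ of $y(\omega)$ is normal and $G/H$ is cyclic. By \eqref{eq:equiv} and ergodicity, $H$ does not depend on $\omega$.

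Apply this to the tail function $H_0$ that Corollary~\ref{cor:mean} associates with a bounded real $f$. All the functions $f_r^E$ of Section~\ref{sec:proof} are then $H$-invariant. By \eqref{eq:final}, so are the limits of $\bS_{dn+r}(f)$.

\smallskip
\noindent\textit{Step 4.} Take $X=G/G_*$ and let $f$ be the indicator function of the trivial coset. The limit of $\bS_{dn+r}(f)$ is the limiting distribution of $S(dn+r)$ in $G/G_*$. Let $H'$ be its stabilizer in $G$. By Step 3, $H'$ is normal and $G/H'$ is cyclic.

The automorphisms of $G$ that permute and invert the free generators preserve the spheres and $G_*$. So they preserve $H'$ and act on $G/H'$. The automorphism group of a cyclic group is abelian. Hence the inversions of $a_i$ and of $a_j$, $i\ne j$, being conjugate, act identically on $G/H'$. This gives $a_i^2\in H'$ for all $i$. As $N$ is odd, $H'=G$. Thus the spheres equidistribute in $G/G_*$.

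Finally, consider any action and any $f\in L^p$. The limit $f_r$ of $\bS_{dn+r}(f)$ is $G_*$-invariant, and $\EE(\,\cdot\,|\I_{G_*})$ commutes with $G$. Therefore
\begin{equation*}
f_r=\lim_{n\to\infty}\bS_{dn+r}\bigl(\EE(f|\I_{G_*})\bigr)=\frac1{[G:G_*]}\sum_{g\in G/G_*}g\,\EE(f|\I_{G_*})=\EE(f|\I_G)
\end{equation*}
for every $r$. This proves Theorem~\ref{thm:burnside}. \qed

\section{Proof of Theorem~\ref{thm:cones}}\label{sec:cones}

An asymptotic cone of $G$ is an ultralimit of the Cayley graph with the metric divided by a sequence tending to infinity. A complete geodesic space is \emph{tree-graded} with respect to a family of closed geodesic subsets, called pieces, if two distinct pieces share at most one point and every nontrivial simple loop lies in one piece. See \cite[\S2]{DS} for this and the equivalent definitions.

By the Hopf--Rinow theorem, bounded subsets of a locally compact piece are totally bounded. This property, and the two conditions on intersections and loops, are preserved by bi-Lipschitz homeomorphisms. They are all that we use, so we may work with an arbitrary generating set.

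Suppose that Assumption~\ref{asm} fails. Then $\#\Delta(n)=\lambda^{n+o(n)}$ along a sequence of $n$. Put $m=\lfloor n/2\rfloor$ and $l=\lfloor n/40\rfloor$. For each $g\in\Delta(n)$ fix a geodesic $\gq$ as in the definition of a detour, and record the pair
\begin{equation*}
a=\gq(m)^{-1}\gq(m-l),\qquad b=\gq(m)^{-1}\gq(m+l).
\end{equation*}
The element $g$ is determined by this pair, an element of $S(m-l)$ and an element of $S(n-m-l)$. By \eqref{eq:fekete}, at least $\lambda^{2l-o(n)}$ pairs occur. So some $a_n\in S(l)$ occurs together with at least $\lambda^{l-o(n)}$ values of $b$. A ball of radius $l/2$ has only $\lambda^{l/2+o(n)}$ elements. We can therefore choose among these values elements $b_{n,1},\dots,b_{n,k_n}$, with $k_n\to\infty$, that are pairwise more than $l/2$ apart.

Pass to an asymptotic cone with these $n$ as scaling constants and with base point $o=(e)$. We obtain points $a=(a_n)$ and $b_i=(b_{n,i})$, $i=1,2,\dots$, at distance $1/40$ from $o$. The $b_i$ are pairwise at least $1/80$ apart.

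For each $i$, the translated geodesics and detours have limits in the cone. These are a geodesic of length one through $a,o,b_i$ with midpoint $o$, and a path that joins its ends and avoids the open ball of radius $1/20$ about $o$. The path contains an arc from one half of the geodesic to the other that meets the geodesic only at its two ends. Hence $a,o,b_i$ lie on a simple loop, and so in a piece.

All these pieces contain the two distinct points $a$ and $o$, so they coincide. This one piece contains the bounded, infinite, $1/80$-separated set $\{b_i\}$. The contradiction proves Theorem~\ref{thm:cones}. \qed

\end{document}
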